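# Commensurated subgroups and superrigidity of lattices in products

Claude

*Autonomous unpublished manuscript*

**Abstract.** The simplicity of Burger–Mozes lattices and of Kac–Moody lattices rests on a theorem about normal subgroups of lattices in products. We extend that theorem to commensurated subgroups with dense projections. The factors are arbitrary compactly generated groups, and no spectral gap is assumed. For Burger–Mozes lattices and Kazhdan Kac–Moody lattices, we determine all commensurated subgroups that are non-discrete in at least one factor. This gives a superrigidity theorem whose target is an arbitrary locally compact group. The main tool is a contraction group attached to a random path in a totally disconnected group.

## Introduction

Irreducible lattices in products of locally compact groups share two properties with arithmetic groups of higher rank. The first is the normal subgroup property [Sh, BS], which leads to the simple groups of Burger–Mozes [BM2] and Caprace–Rémy [CR]. The second is superrigidity for actions on non-positively curved spaces [Mo, GKM, CR].

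Both are parts of one problem. A subgroup Λ of Γ is *commensurated* if Λ ∩ γΛγ⁻¹ has finite index in Λ for every γ ∈ Γ. These subgroups are the preimages of compact open subgroups under homomorphisms to locally compact groups. Classifying them therefore means proving superrigidity with no geometric assumption on the target.

For arithmetic groups this is the problem of Margulis and Zimmer. Results were obtained by Venkataramana [Ve] and Shalom–Willis [SW], and for all non-uniform higher rank lattices in real semisimple groups by Shalom–Venkataramana–Willis [SVW]. Outside the linear setting, Creutz–Shalom [CS] treat normal subgroups of dense commensurators. Le Boudec–Reid [LR] treat their finitely generated commensurated subgroups, under assumptions on the local structure.

Our first result holds in the generality of [Sh, BS]. Integrability is recalled in §0.1. It holds for cocompact lattices and for twin building lattices.

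**Finite index theorem.** *Let G₁, G₂ be compactly generated locally compact groups, and let Γ be an integrable irreducible lattice in G = G₁ × G₂. Let Λ be a commensurated subgroup of Γ whose finite index subgroups all project densely to G₁ and to G₂. Assume that no nonzero continuous homomorphism G → ℝ vanishes on Λ. Then Λ has finite index in Γ.*

For normal Λ, this is the case of the Bader–Shalom theorem that is used to prove simplicity.

We can go further for the lattices called *admissible* in §4.1. They include:

- the cocompact irreducible lattices in products of two simple tree groups that are 2-transitive on the boundary, such as the simple groups of [BM2];
- the simple Kazhdan Kac–Moody groups of [CR], that is, the split groups of indecomposable, indefinite, 2-spherical type and rank n over 𝐅_q with q > 1764ⁿ.

Fix compact open subgroups Uᵢ < Gᵢ and put Γᵢ = Γ ∩ prᵢ⁻¹(Uᵢ). In these examples one may take for Γ₁, Γ₂ vertex stabilizers in the two trees, or the two Borel subgroups.

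**Commensurated subgroup theorem.** *Let Γ be admissible. A commensurated subgroup whose projection to Gᵢ is not discrete is commensurable with Γᵢ or with Γ.*

**Superrigidity corollary.** *Let Γ be admissible and simple, and let φ be a homomorphism with dense image from Γ to any non-compact locally compact group H. Suppose that φ is not proper on Γᵢ. Then H has a compact normal subgroup K such that Γ → H/K extends to a topological isomorphism Gᵢ → H/K.*

The hypothesis on Γᵢ is also necessary, because Γᵢ is infinite and bounded in Gᵢ.

**Finite generation corollary.** *An admissible cocompact lattice of a product of two trees has exactly four commensurability classes of finitely generated commensurated subgroups: those of 1, Γ₁, Γ₂ and Γ.*

These results fall short of a full solution of the Margulis–Zimmer problem for admissible lattices. Apart from the last corollary, we do not exclude an infinite commensurated subgroup that is discrete in *both* factors. Its projections would be discrete groups with dense commensurator, as in the Greenberg–Shalom problem (see [BFML]).

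The proofs study the index [V : V ∩ hVh⁻¹], where V is a compact open subgroup of the target and h follows a random walk driven by one factor. A spectral argument shows that this index grows exponentially, as in Furstenberg's theorem on random matrices [Fu]. Exponential growth forces the path to have a nontrivial contraction group. This is a random counterpart of a theorem of Baumgartner–Willis [BW] on a single automorphism. Since the factors commute, the contraction group does not depend on the coordinate in the other factor. Density then makes it normal, and we may assume that the target has no such normal subgroup.

**Structure of the paper.** Section 0 lists the results we quote. Section 1 proves positivity of the growth rate, and Section 2 studies contraction groups. The finite index theorem is proved in Section 3 and the commensurated subgroup theorem in Section 4. Section 5 contains the two corollaries.

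## 0. Notation and general references

All locally compact groups are second countable. We write t.d.l.c. for totally disconnected locally compact.

### 0.1. About lattices

Throughout, G = G₁ × G₂ is compactly generated and Γ is an *irreducible* lattice, meaning that both projections prᵢ(Γ) are dense. Haar measure is normalized so that Γ\G has volume 1. For a Borel fundamental domain Ω, define χ : G → Γ by g ∈ χ(g)Ω.

We always assume that Γ is *integrable*. This means that Γ has a finite generating set Σ, and that Ω can be chosen so that every compact set Q ⊂ G meets only finitely many translates γΩ and satisfies

$$\sup_{s\in Q}\int_\Omega |\chi(gs)|_\Sigma^2\,dg<\infty .$$

For cocompact Γ we take Ω relatively compact. For twin building lattices the estimate is the uniform integrability theorem of [CR]. The domain used there is open, which gives the finiteness condition.

### 0.2. About totally disconnected groups

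If Λ is commensurated in Γ, the closure Γ//Λ of the image of Γ in Sym(Γ/Λ) is a compactly generated t.d.l.c. group. It has a compact open subgroup whose preimage is Λ [SW].

A locally compact group is *locally elliptic* if each compact subset lies in a compact subgroup. Every t.d.l.c. group H has a largest closed normal locally elliptic subgroup R(H), and R(H/R(H)) is trivial (Platonov; see [CH, §4.D]).

In a t.d.l.c. group, the closure L of an increasing union D of compact subgroups is locally elliptic. Indeed, let O be compact open in L. Any compact subset of L lies in a compact symmetric set Q = OQO. Write Q = EO with E ⊂ D finite and symmetric. Then OE ⊂ EO, so ⟨E⟩O is a subgroup, and it is compact.

The space Sub(H) of closed subgroups carries the compact metrizable Chabauty topology. We use two further results.

- **(Q1)** [Sc, BL] Let A be a group of automorphisms of a t.d.l.c. group, and W a compact open subgroup. If the indices [aW : aW ∩ W], a ∈ A, are bounded, then A preserves a compact open subgroup.
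- **(Q2)** [BEW, Theorem 4.8] In a non-discrete, compactly generated, topologically simple t.d.l.c. group, only the identity has an open centralizer.

### 0.3. About cohomology and normal subgroups

- **(Q3)** [Sh, Theorem 6.1] A compactly generated group without property (T) has an irreducible unitary representation with nonzero reduced first cohomology.
- **(Q4)** [Sh, Theorems 4.1 and 0.8] If a unitary representation of Γ has nonzero reduced first cohomology, then it has a nonzero subrepresentation that extends continuously to G through one of the factors. Every homomorphism Γ → ℝ extends continuously to G.
- **(Q5)** [BS, Theorem 1.3] If a normal subgroup N of Γ has dense projections, then Γ/N is amenable.

## 1. Index growth along random walks

In Sections 1 and 2, φ : Γ → H is a homomorphism with dense image in a unimodular t.d.l.c. group. We fix a compact open subgroup V and give it volume 1. Let π be the conjugation representation on L²(H), and put

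$$\ell(h)=\log[V:V\cap hVh^{-1}].$$

The function ℓ is symmetric and subadditive. Changing V changes it by a bounded amount. Moreover

$$\langle\pi(h)1_V,1_V\rangle=e^{-\ell(h)}.$$

### 1.1. Two averaging lemmas

**Lemma 1.** *(i) For every unitary representation of H, restriction to Γ is injective on reduced first cohomology.*

*(ii) If π has almost invariant vectors for Γ, then it has almost invariant vectors for H.*

*Proof.* Let H act continuously by affine isometries on a Banach space. Suppose that ‖γvₖ − vₖ‖ → 0 for every γ ∈ φ(Γ). Write p_W for averaging over a compact open subgroup W.

Fix γ ∈ φ(Γ) and put W = V ∩ γVγ⁻¹. By density, V = ⊔ Wλⱼ with λⱼ ∈ φ(Γ). Hence

$$\|p_Vv_k-p_Wv_k\|\le\max_j\|\lambda_jv_k-v_k\|\to0 .$$

The same holds with γVγ⁻¹ in place of V. Since $\gamma p_Vv_k=p_{\gamma V\gamma^{-1}}\gamma v_k$, the points $p_Vv_k$ are asymptotically fixed by γ. They are also fixed by V. They are therefore asymptotically fixed uniformly on compact subsets of H. This proves (i).

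For (ii), apply this argument in L¹(H) to the probability densities |vₖ|², and then take square roots. ∎

**Lemma 2.** *A subgroup of H that fixes a nonzero vector of π normalizes a compact open subgroup.*

*Proof.* Let A fix the unit vector v, and let λ be the left regular representation. The set {h : |⟨λ(h)v, v⟩| ≥ 1/2} is a compact neighborhood of 1, invariant under conjugation by A. It contains a compact open subgroup W together with all its A-conjugates. It is covered by finitely many cosets of W, so (Q1) applies. ∎

### 1.2. The drift

On Gᵢ, choose a symmetric probability measure νᵢ whose density is continuous, compactly supported, and positive on a generating neighborhood of 1. Put μᵢ = νᵢ ∗ νᵢ and μ = μ₁ × μ₂.

Let ν be one of μ, μ₁, μ₂. Take g uniformly distributed in Ω and, independently, increments s₁, s₂, … that are independent of law ν. Set

$$w_k=s_1\cdots s_k,\qquad x_k=\varphi(\chi(gw_k)).$$

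Thus x₀ = 1. The increments xₖ⁻¹xₖ₊₁ form a stationary sequence, and 𝔼ℓ(x₁) is finite. Define the *drift*

$$\kappa(\nu)=\lim_{k\to\infty}\tfrac1k\,\mathbb E\,\ell(x_k).$$

The function $s\mapsto\int_\Omega\ell(\varphi\chi(gs))\,dg$ is subadditive on G. Since the factors commute, it follows that

$$\kappa(\mu)\le\kappa(\mu_1)+\kappa(\mu_2).\tag{1}$$

Let Π be the representation of G induced from π∘φ. It acts by right translation on the Γ-equivariant maps ψ : G → L²(H) that are square integrable on Ω. The formula $f(g)=\pi(\varphi\chi(g))1_V$ defines a unit vector, and

$$\langle\Pi(\nu)^kf,f\rangle=\mathbb E\,e^{-\ell(x_k)}.\tag{2}$$

**Proposition 3.** *If π has no almost invariant vectors for Γ, then κ(μ) > 0.*

**Remark.** We do not assume that G has a spectral gap on Γ\G. The proof uses only the visits of the walk to a compact set.

*Proof.* Put M = Π(μ), so that 0 ≤ M ≤ 1. Set

$$\mathcal E(\psi)=\langle(1-M)\psi,\psi\rangle=\tfrac12\int\|\Pi(s)\psi-\psi\|^2\,d\mu(s).$$

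Choose a relatively compact set K ⊂ Ω of measure m > 0, and let Q = K ∪ ΣK. For some r, the density of $\mu^{*r}$ is bounded below on Q⁻¹Q. Since 1 − Mʳ ≤ r(1 − M), we get

$$\iint_{Q\times Q}\|\psi(g)-\psi(g')\|^2\,dg\,dg'=O(\mathcal E(\psi)).$$

Let v be the mean of ψ over K. For σ ∈ Σ, the mean over σK is π(φσ)v. Hence ‖π(φσ)v − v‖² = O(𝓔(ψ)), and the hypothesis gives ‖v‖² = O(𝓔(ψ)). We also have $\int_K\|\psi-v\|^2=O(\mathcal E(\psi))$.

Let P be multiplication by the indicator function of ΓK. We have shown that M ≤ 1 − cP for some 0 < c < 1. With $D=(1-cP)^{-1/2}$ this reads 0 ≤ DMD ≤ 1. Let Nₖ count the times 1 ≤ j < k at which gwⱼ ∈ ΓK. Then

$$\mathbb E\big[(1-c)^{-N_k}e^{-\ell(x_k)}\big]=\langle M(D^2M)^{k-1}f,f\rangle=\langle(DMD)^kD^{-1}f,D^{-1}f\rangle\le1 .$$

Jensen's inequality gives 𝔼ℓ(xₖ) ≥ (k − 1) m |log(1 − c)|. ∎

## 2. Contraction groups of random paths

Fix i ∈ {1, 2}. In this section the increments ω = (s₁, s₂, …) have law μᵢ.

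### 2.1. Definition

Let g ∈ G, let W < H be compact open, and let K ⊂ G be compact. Put

$$C_{W,K}(g,\omega)=\bigcup_{m\ge0}\ \bigcap_{k\ge m}\ \bigcap_{\gamma\in\Gamma\cap gw_kK}\varphi(\gamma)W\varphi(\gamma)^{-1},
\qquad C_i(g,\omega)=\bigcap_{W,K}\overline{C_{W,K}(g,\omega)}.$$

An empty intersection is understood to be H. The last intersection may be taken along a cofinal sequence of pairs (W, K). Monotone sequences converge in Sub(H), so Cᵢ is a Borel map to Sub(H).

**Lemma 4.** *The following hold.*

1. *Cᵢ(γg, ω) = φ(γ)Cᵢ(g, ω)φ(γ)⁻¹ for γ ∈ Γ.*
2. *Cᵢ(g, (s₁, s₂, …)) = Cᵢ(gs₁, (s₂, s₃, …)).*
3. *Cᵢ(g, ω) depends on g only through prᵢ(g).*
4. *Cᵢ(g, ω) is almost surely locally elliptic.*

*Proof.* The first two assertions are immediate. If g′ lies in the other factor, then gg′wₖK = gwₖ(g′K), which gives the third.

By Poincaré recurrence on Γ\G, there is almost surely a compact K such that Γ ∩ gwₖK is nonempty for infinitely many k. For this K, the group $C_{W,K}$ is an increasing union of compact subgroups. Its closure is locally elliptic by §0.2. ∎

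### 2.2. The normalizer

Let Nᵢ be the set of h ∈ H such that (1, h) lies in the closure of the image of Γ in Gᵢ × H.

**Proposition 5.** *Almost surely, Nᵢ normalizes Cᵢ(g, ω).*

*Proof.* For a continuous function u on Sub(H), put

$$F(g,h)=\int u\big(h^{-1}C_i(g,\omega)h\big)\,d\omega .$$

By Lemma 4, F is a bounded left Γ-invariant function on Gᵢ × H, and it satisfies F(g, h) = ∫F(gs, h) dμᵢ(s). Since μᵢ has a density, F is continuous in g, uniformly in h. It is continuous in h by dominated convergence. So F is continuous, and hence invariant under the closure of Γ. In particular F(g, n) = F(g, 1) for n ∈ Nᵢ.

The conditional expectation of u(h⁻¹Cᵢ(g, ω)h) given s₁, …, sₖ is F(gwₖ, h). Martingale convergence therefore gives u(n⁻¹Cᵢn) = u(Cᵢ) almost surely. Let u and n run through countable dense sets. ∎

### 2.3. Contraction detects the drift

**Proposition 6.** *If Cᵢ is almost surely trivial, then κ(μᵢ) = 0.*

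*Proof.* For a subgroup D of H and compact open subgroups A and B, define

$$[A:B]_D=\log[D\cap A:D\cap A\cap B]-\log[D\cap B:D\cap A\cap B].$$

This is additive: $[A:B]_D+[B:B']_D=[A:B']_D$. The first index counts the cosets of A ∩ B in A that meet D, and similarly for the second. These cosets are compact and open. Hence $[A:B]_D$ is unchanged when D is replaced by its closure, and it is continuous in D ∈ Sub(H).

For a compact open subgroup W, write Wₖ = xₖWxₖ⁻¹ and

$$S_m=\bigcap_{k\ge m}W_k,\qquad D_W=\bigcup_mS_m .$$

We claim that, for every W,

$$\mathbb E\,[V_1:V_0]_{D_W}=\kappa(\mu_i).\tag{3}$$

The bounded variables $[W_1:V_1]_{D_W}$ and $[W_0:V_0]_{D_W}$ have the same law. So we may replace V by W in (3). By dominated convergence, the left side is then the limit of $a_m=\mathbb E[W_1:W_0]_{S_m}$.

For sets of times I and J, write $W_J=\bigcap_{k\in J}W_k$ and $e(I\mid J)=\log[W_J:W_{I\cup J}]$. This quantity obeys the chain rule and decreases when J grows. Stationarity and additivity give

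$$a_1+\dots+a_m=\mathbb E\,[W_m:W_0]_{S_m}=\mathbb E\,e(0\mid[m,\infty)).$$

On the other hand, 𝔼 e(0 | m) = mκ(μᵢ) + o(m). The chain rule and monotonicity give

$$0\le e(0\mid m)-e(0\mid[m,\infty))\le e([0,m)\mid m)-e([0,m)\mid[m,\infty)).$$

Put hⱼ = 𝔼 e(0 | [1, j]). This sequence decreases to $h_\infty=\mathbb E\,e(0\mid[1,\infty))$. The expectation of the right side above is $\sum_{j=1}^m(h_j-h_\infty)=o(m)$. So the Cesàro means of aₘ tend to κ(μᵢ), which proves (3).

Next, given W′ and K, the set E = Γ ∩ ΩK is finite. Every γ ∈ Γ ∩ gwₖK lies in χ(gwₖ)E. Therefore $D_W\subset C_{W',K}$ as soon as W is contained in φ(e)W′φ(e)⁻¹ for all e ∈ E. It follows that $\bigcap_W\overline{D_W}\subset C_i$.

Now let W decrease to 1. By hypothesis $\overline{D_W}$ tends almost surely to the trivial group. The integrand in (3) thus tends to 0, and it is dominated by ℓ(x₁). ∎

## 3. Commensurated subgroups with dense projections

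**Theorem 7.** *Let Λ be commensurated in Γ. Assume that every finite index subgroup of Λ has dense projections, and that no nonzero continuous homomorphism G → ℝ vanishes on Λ. Then Λ has finite index.*

*Proof.* We must show that H = Γ//Λ is compact. The preimage in Γ of each compact open subgroup of H is dense in Gᵢ. Hence Γ is dense in Gᵢ × H for i = 1, 2.

*The group H has property (T).* Otherwise, choose an irreducible representation ρ as in (Q3). Its restriction to Γ is irreducible, and has nonzero reduced cohomology by Lemma 1(i). By (Q4) it extends to a continuous representation of some Gᵢ.

We now have two continuous representations of Gᵢ × H, each factoring through a different factor, which agree on the dense subgroup Γ. Both are therefore trivial. So there is a nonzero continuous homomorphism H → ℝ. Its restriction to Γ vanishes on Λ and extends to G by (Q4). This contradicts the hypothesis.

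*The group H′ = H/R(H) is discrete.* It has property (T), so it is unimodular and Sections 1 and 2 apply to it. Here N₁ = N₂ = H′. By Lemma 4 and Proposition 5, the groups C₁ and C₂ are almost surely normal and locally elliptic. They are thus trivial. Proposition 6 and (1) give κ(μ) = 0.

By Proposition 3 and Lemma 1(ii), the conjugation representation of H′ has almost invariant vectors. By property (T) it has a nonzero invariant vector. Lemma 2 provides a compact open normal subgroup, which is trivial because R(H′) is trivial.

*Conclusion.* We now have H′ = Γ/N, where N contains a finite index subgroup of Λ. By (Q5), H′ is amenable. Having property (T), it is finite. So R(H) has finite index in H and is compactly generated. Being locally elliptic, it is compact. ∎

## 4. Commensurated subgroups with a non-discrete projection

### 4.1. Admissible lattices

**Definition.** *The integrable irreducible lattice Γ is* admissible *if G₁ and G₂ are non-discrete, abstractly simple t.d.l.c. groups and one of the following holds.*

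- **(K)** *Each Gᵢ has property (T), and its proper open commensurated subgroups are compact.*
- **(BM)** *The lattice is cocompact. Each Gᵢ is a closed automorphism group of a locally finite tree Tᵢ with all degrees at least 3, and is 2-transitive on ∂Tᵢ.*

In case (BM), vertex stabilizers of Gᵢ are transitive on spheres [BM1, Lemma 3.1.1]. Proper open subgroups of Gᵢ are compact, by the Howe–Moore property [BM2, §4].

The Kac–Moody groups of the introduction satisfy (K), with G₁ and G₂ their closures in the automorphism groups of the two buildings. These closures are abstractly simple by [Ma] and have property (T) by [DJ]. If O is a proper open commensurated subgroup of Gᵢ, then Gᵢ → Gᵢ//O is a nontrivial continuous homomorphism. It is proper by the properness theorem of [CR], so O is compact.

From now on Γ is admissible. We record three consequences.

- Both projections are injective on Γ, because their kernels are discrete normal subgroups of the factors.
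- The group Γ₁ projects to a lattice of G₂, and Γ₂ to a lattice of G₁. Both groups are finitely generated, and in case (K) they have property (T).
- By (Q4), Hom(Γ, ℝ) = 0. So every locally compact group in which Γ has dense image is unimodular.

The statements below remain valid with the indices exchanged.

### 4.2. Closures of projections

**Lemma 8.** *Let Λ be commensurated, with non-discrete projection to G₁. Then the closure of pr₁(Λ ∩ Γ₁) is open. The closure of pr₁(Λ) is either compact open or equal to G₁.*

**Remark.** The normalization argument below comes from [CM, CKRW], and the use of Baire's theorem from [CRW].

*Proof.* We identify Γ with pr₁(Γ). The closure S of Λ ∩ Γ₁ is an infinite subgroup of U₁, commensurated by Γ. Let Σ₁ be a finite symmetric generating set of Γ₁. Choose an open normal subgroup U′ of U₁ such that S′ = S ∩ U′ lies in σ⁻¹Sσ for every σ ∈ Σ₁. Then σS′σ⁻¹ ⊂ S′ for these σ. So S′ is normalized by Γ₁, and hence by U₁.

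It follows that S′ is commensurated by ΓU₁ = G₁ and has countably many conjugates. These conjugates generate G₁, by simplicity. A product of finitely many of them lies in finitely many left cosets of S′. Thus S′ has countable index, and it is open by Baire's theorem.

The closure O of Λ is therefore open. It is commensurated by ΓO = G₁, so it is compact or equal to G₁. ∎

### 4.3. One dense projection

**Proposition 9.** *A commensurated subgroup Λ with dense projection to G₁ has finite index.*

*Proof.* Since G₁ is infinite and simple, the finite index subgroups of Λ are also dense in G₁. Let H be the quotient of Γ//Λ by its locally elliptic radical. Then Γ is dense in G₁ × H. As in Theorem 7, C₁ is almost surely trivial, so

$$\kappa(\mu_1)=0 .$$

Put Λ⁺ = φ⁻¹(V). This group contains a finite index subgroup of Λ. We claim that **its projection to G₂ is not discrete**.

Granting the claim, we conclude as follows. The group Λ⁺ ∩ Γ₁ is infinite and discrete in G₂, so pr₂(Λ⁺) is unbounded. It is dense by Lemma 8. By Theorem 7, Λ⁺ has finite index. So H is compact, hence trivial. Thus Γ//Λ is locally elliptic and compactly generated, hence compact.

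*Proof of the claim in case (K).* By (2) and Jensen's inequality, Π(μ₁) has norm 1. So G₁ has almost invariant vectors in Π, and therefore invariant ones. The group G₂ acts on the space of these vectors. Hence some nonzero ψ is fixed by G₁ × U, where U is compact open in G₂.

Since G = Γ(G₁ × U), the value of ψ on G₁ × U is a nonzero vector of π. It is fixed by Γ ∩ (G₁ × U). By Lemma 2, this group normalizes a subgroup Λ′ commensurable with Λ⁺.

Suppose that pr₂(Λ′) is discrete. Then it is closed, hence normalized by U. Each of its elements has a finite U-conjugacy class, and so an open centralizer. This contradicts (Q2).

*Proof of the claim in case (BM).* Suppose that pr₂(Λ⁺) is discrete. Fix vertices oᵢ ∈ Tᵢ and write γₖ = χ(gwₖ) for the walk driven by μ₁. Then γₖ moves o₂ by O(1) and o₁ by O(k).

Since G₁ is not amenable, convolution by μ₁ on L²(G₁) has norm ρ < 1. Consequently

$$\sup_{\gamma\in\Gamma}\mathbb P(\gamma_k=\gamma)=O(\rho^k).\tag{4}$$

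Being dense in G₁, the group Λ⁺ contains a free group Φ of rank 2 whose nontrivial elements are hyperbolic on T₁. Fix 0 < ε < 1. For large k, with probability at least 1/2,

$$[\Phi:\Phi\cap\gamma_k\Lambda^+\gamma_k^{-1}]\le e^{\ell(x_k)}\le e^{\varepsilon k}.$$

On this event, two elements of the ball of radius ⌈εk⌉ in Φ lie in the same coset. So there is λ ∈ Φ∖{1}, of length at most 2⌈εk⌉, such that λ′ = γₖ⁻¹λγₖ belongs to Λ⁺.

Both λ and λ′ move o₂ by O(εk + 1). Since Λ⁺ acts properly on T₂, for large k there are at most $e^{C\varepsilon k}$ possible pairs (λ, λ′), with C independent of ε. Some fixed pair therefore satisfies

$$\mathbb P(\gamma_k^{-1}\lambda\gamma_k=\lambda')\ge\tfrac12e^{-C\varepsilon k}.\tag{5}$$

Only O(k) values of γₖ satisfy this equation. Indeed, let γ and γ′ be two such values. Then γγ′⁻¹ centralizes λ and preserves its axis in T₁. Let y be the vertex of that axis nearest to o₁. The element γγ′⁻¹ sends y to one of O(k) vertices of the axis, and it sends o₂ to one of O(1) vertices. The vertex stabilizers of Γ in T₁ × T₂ have bounded order, which gives the count.

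Now (4) and (5) yield $e^{-C\varepsilon k}=O(k\rho^k)$. This is false for small ε. ∎

### 4.4. One bounded projection

**Lemma 10.** *Let φ : Γ → H have dense image in a locally compact group. Let p : H → G₁ be a continuous surjection with p∘φ = pr₁. If N = ker p is central and isomorphic to ℤʳ or ℝʳ, then r = 0.*

*Proof.* In case (K), the open subgroup p⁻¹(U₁) contains φ(Γ₁) densely, so it has property (T). Its cocompact normal subgroup N then has property (T), and r = 0.

In case (BM), Γ is discrete in H × G₂, and Γ\(H × G₂) is a principal N-bundle over the compact space Γ\G. Choose a Borel section σ with relatively compact image. The equation

$$\sigma(z)h=\sigma(zp(h))\,c(z,h)$$

defines an N-valued cocycle, bounded when h stays in a compact set. Integration over z gives a continuous homomorphism H → ℝʳ that restricts to the inclusion on N. Since Hom(Γ, ℝ) = 0, we get r = 0. ∎

**Proposition 11.** *An infinite subgroup Λ of Γ₁ that is commensurated by Γ has finite index in Γ₁.*

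*Proof.* Let H be the closure of Γ in G₁ × (Γ//Λ), and let p : H → G₁ be the projection. The closure of Λ is compact open in H. By Lemma 8, p is open and surjective. Put N = ker p.

The group L = p⁻¹(U₁) is the closure of Γ₁, so it is compactly generated. So is its cocompact subgroup N. It suffices to show that N is compact, for then L is compact. Thus it suffices to show that N = R(N). We replace H by H/R(N), so that R(N) = 1, and we prove that N is trivial.

*Step 1: C₁ centralizes N.* The closure of Γ in G₁ × H is the graph of p, so N₁ = N. By Proposition 5, N almost surely normalizes C₁. The group C₁ ∩ N is then closed, normal and locally elliptic in N, hence trivial. Since [C₁, N] ⊂ C₁ ∩ N, the two groups commute.

*Step 2: C₁ is nontrivial with positive probability.* Otherwise κ(μ₁) = 0, by Proposition 6. Let ℓ′ be the index function of p(V) on G₁. Then ℓ′∘p ≤ ℓ. The element p(xₖ) differs from wₖ by a left and a right factor whose laws do not depend on k. Hence ℓ′(wₖ)/k → 0 in probability.

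In case (K), this shows that μ₁ has norm 1 in the conjugation representation on L²(G₁). Property (T) and Lemma 2 then give a compact open normal subgroup of G₁, which is absurd.

In case (BM), transitivity on spheres gives ℓ′(s) ≥ d(o₁, so₁) log 2 − O(1). The walk has positive speed because G₁ is not amenable. This is again a contradiction.

*Step 3: N has cocompact center.* Let Y be the centralizer of N in H. By Steps 1 and 2, the normal subgroup p(Y) is nontrivial. So p(Y) = G₁ and H = YN.

It follows that H maps onto G₁ × H/Y, so Γ is dense in this product. The preimage in Γ of a compact open subgroup of H/Y is therefore dense in G₁. By Proposition 9, the group H/Y ≅ N/Z(N) is compact.

*Step 4: conclusion.* Recall that N has no nontrivial compact normal subgroup. A compact open subgroup W of N is normalized by the finite index subgroup WZ(N). Its normal core is thus open, and so N is discrete.

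Now Z(N) has finite index in N. By Schur's theorem [N, N] is finite, hence trivial. The torsion subgroup of the finitely generated abelian group N is trivial for the same reason. So N ≅ ℤʳ. In particular N ⊂ Y, whence H = Y and N is central. Lemma 10 gives N = 1. ∎

### 4.5. The classification

**Theorem 12.** *Let Λ be a commensurated subgroup of an admissible lattice Γ. If its projection to Gᵢ is not discrete, then Λ is commensurable with Γᵢ or with Γ.*

*Proof.* Take i = 1. The group Λ ∩ Γ₁ is infinite and commensurated, so it has finite index in Γ₁ by Proposition 11. By Lemma 8, pr₁(Λ) is bounded or dense. In the first case Λ ∩ Γ₁ also has finite index in Λ. In the second case Proposition 9 applies. ∎

## 5. Superrigidity

### 5.1. Arbitrary locally compact targets

**Corollary 13.** *Let Γ be admissible, and let φ : Γ → H have dense image in a non-compact locally compact group. Assume that H is totally disconnected or that Γ is simple. If φ is not proper on Γᵢ, then there is a continuous open surjection p : H → Gᵢ with compact kernel such that p∘φ = prᵢ.*

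*Proof.* Take i = 1, and suppose first that H is totally disconnected. Let V be compact open. The group Λ = φ⁻¹(V) has infinite index in Γ and infinite intersection with Γ₁. By Theorem 12 it is commensurable with Γ₁.

Let D be the closure of Γ in G₁ × H. Its open subgroups D ∩ (G₁ × V) and D ∩ (U₁ × H) are the closures of Λ and Γ₁, so they are compact. Both projections of D are therefore proper, and hence surjective. The kernel of D → H is a compact normal subgroup of G₁, so it is trivial. Thus D is the graph of the required map p.

Now let Γ be simple and H arbitrary. After dividing by the largest compact normal subgroup of H°, we may assume that H° is a Lie group with no nontrivial compact normal subgroup. By Mal'cev's theorem, Γ acts trivially on its Lie algebra. So H° is central and isomorphic to ℝʳ.

The quotient H/H° is not compact. Otherwise it would be profinite, Γ would map into the abelian group H°, and H would be trivial.

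The first case now gives a surjection p : H → G₁ whose kernel is a central extension of a compact group by ℝʳ. Such a group has the form ℝʳ × K, with K compact and characteristic. Lemma 10, applied to H/K, shows that r = 0. ∎

### 5.2. Finitely generated commensurated subgroups

**Corollary 14.** *In case (BM), every infinite finitely generated commensurated subgroup Λ is commensurable with Γ₁, Γ₂ or Γ.*

*Proof.* By Theorem 12 we may assume that Λ acts properly on both trees. Commensurable groups have the same minimal subtree. So the minimal subtree of Λ in Tᵢ is Γ-invariant, and it equals Tᵢ. Being finitely generated, Λ acts cocompactly on both trees.

This yields a Λ-equivariant homeomorphism ∂T₁ → ∂T₂. It matches the attracting points of each element λ ∈ Λ of infinite order. These points are dense, and for every γ ∈ Γ some positive power of γλγ⁻¹ lies in Λ. Hence the homeomorphism is Γ-equivariant.

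But Γ₁ acts equicontinuously on ∂T₁ and contains elements that are hyperbolic on T₂. This is a contradiction. ∎
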